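\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcr}{\mathcal R}
\newcommand{\mcv}{\mathcal V}
\newcommand{\mcy}{\mathcal Y}

\title[Resonances of symmetric scatterers]{Sharp lower bounds on the number of resonances of symmetric scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove optimal lower bounds on resonance-counting functions for scatterers in $\R^d$ having a single symmetry. For odd $d\ge3$, every Lipschitz obstacle which is centrally symmetric, or invariant under a one-parameter group of rotations, has at least $cr^d$ Dirichlet and at least $cr^d$ Neumann resonances of modulus at most $r$, for all large $r$. The same bound holds for every nonzero, bounded, compactly supported, even potential of fixed sign. For even $d$ it holds on each nonphysical sheet for all such real potentials, with no condition on the sign.
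\end{abstract}

\maketitle

\section{Introduction}

This paper is about lower bounds on the number of resonances in Euclidean scattering. An obstacle or potential in $\R^d$ has $O(r^d)$ resonances of modulus at most $r$, and a basic question is which scatterers have that many. We show that in several settings one symmetry is enough. We make no assumption of genericity, convexity or trapping.

By a \emph{potential} we mean a real, compactly supported $V\in L^\infty(\R^d)$ which is not zero almost everywhere. It is \emph{even} if $V(-x)=V(x)$. By an \emph{obstacle} we mean a nonempty bounded open set $\mco$ with Lipschitz boundary such that $\Omega=\R^d\setminus\overline\mco$ is connected. Let $P$ be $-\Delta+V$, or the Dirichlet or Neumann Laplacian on $\Omega$, and let $R(\lambda)=(P-\lambda^2)^{-1}$ for $\lambda\in\Lambda_0=\{0<\arg\lambda<\pi\}$.

The cut-off resolvent continues meromorphically to $\C$ for odd $d$, and to the logarithmic cover $\Lambda$ of $\C\setminus\{0\}$ for even $d$. Its poles are the resonances, which we count with multiplicity. For odd $d$ let $n(r)$ be the number of resonances with $|\lambda|\le r$. For even $d$ let $n_m(r)$ be the number of such resonances on the sheet $\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}$. Both are $O(r^d)$ \cite{M1,Z1,SZ1,Vo1,Vo2}, so the exponent in the following theorems is optimal.

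\begin{thm}\label{t:obst}
Let $d\ge3$ be odd. Let $\mco$ be an obstacle which is invariant either under $x\mapsto-x$, or under a nontrivial one-parameter group of rotations. Then, for the Dirichlet and for the Neumann problem, there is a $c>0$ such that
$$n(r)\ge cr^d\quad\text{for all large }r.$$
\end{thm}

In $\R^3$ this covers every body of revolution and every centrally symmetric body, whatever its topology or number of components.

For potentials in odd dimensions we use the following condition:
\begin{equation}\label{e:sign}
\begin{gathered}
\text{there is a $\chi\in C_c^\infty(\R^d;\R)$ with $|\nabla\chi|^2\le C|V|$}\\
\text{such that $V$ has fixed sign on $\{\chi\ne1\}$.}
\end{gathered}
\end{equation}
It holds, with $\chi=0$, whenever $V\ge0$ or $V\le0$. It also allows an arbitrary core enclosed by a layer of one sign.

\begin{thm}\label{t:pot}
Let $V$ be an even potential.

\emph{(a)} If $d\ge3$ is odd and \eqref{e:sign} holds, there is a $c>0$ such that $n(r)\ge cr^d$ for all large $r$.

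\emph{(b)} If $d\ge2$ is even, then for every integer $m\ne0$ there is a $c_m>0$ such that $n_m(r)\ge c_mr^d$ for all large $r$.
\end{thm}

Part (b) needs no sign condition and no regularity. It does need $V$ to be real, by the examples of \cite{C2}. Part (a) proves, for its class of potentials, the lower bound conjectured in \cite{Z3}. We do not settle the corresponding questions for scatterers without symmetry.

We compare these theorems with the published literature. In odd dimensions the general lower bound for obstacles and for potentials of fixed sign is $cr^{d-1}$. It is due to Lax and Phillips \cite{LP}, Beale \cite{Be} and Vasy \cite{Va}, and comes from purely imaginary resonances. The order $r^d$ is known for balls and certain radial potentials \cite{Z2,St2}, and under strong trapping hypotheses; see \cite{St1}. For generic potentials in both parities see \cite{C1,CH1,CH2,DV,Cu}.

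In even dimensions Christiansen proved $\limsup\log n_m(r)/\log r=d$ for potentials of fixed sign \cite{C3} and for obstacles \cite{C4}. In \cite{C5} she obtained a sharp bound for obstacles, for a counting function not confined to one sheet.

Our starting point is the paper \cite{CH3} of Christiansen and Hislop. They showed that the symmetry relations of the scattering matrix $S$ must include the antipodal map $(\mcr f)(\theta)=f(-\theta)$, and that for even $d$ and a centrally symmetric scatterer $S(i\sigma)-I$ is skew-adjoint. In odd dimensions $S(i\sigma)-I$ is $\mcr$ times a semidefinite operator. Its eigenvalues have both signs, and those near $-1$ prevent a lower bound on $|\det S(i\sigma)|$.

We avoid this difficulty by using the symmetry to factor $\det S$. Under central symmetry, one factor is the determinant of a positive operator on the imaginary axis. A volume inequality shows that it grows too fast there to have few zeros. Under rotational symmetry, the factor belonging to large angular momenta is close to $1$ at low energy, yet carries most of the scattering phase. This too forces many zeros.

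Section \ref{s:S} collects properties of $S$, and Section \ref{s:few} contains the complex analysis. Section \ref{s:rot} treats rotational symmetry, for general black box operators. Sections \ref{s:odd} and \ref{s:even} treat central symmetry in odd and even dimensions.

Several ingredients are due to others. The semidefiniteness on the imaginary axis goes back to \cite{LP,Be,Va}. Deducing many resonances from the growth of a determinant on that axis is the method of \cite{C1,C3,C4}. That a Weyl term of the wrong form forces resonances is the idea behind \cite{SZ2,C5}. Comparing vanishing at low energy with behavior at high energy was used to prove existence of resonances in \cite{SBZ}.

\section{The scattering matrix and its symmetry sectors}\label{s:S}

Unless we say otherwise, in this section $d\ge2$ has either parity and $P$ is a self-adjoint black box operator, bounded below, as in \cite{SZ1} and \cite[Section 2]{CH3}. We fix $C_0$ so that $R(\lambda)$ has no poles in $\Lambda_0\cap\{|\lambda|\ge C_0\}$, and increase it when convenient. We write $R_0$ for the free resolvent, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $\mcy_l$ for the spherical harmonics of degree $l$. Recall that $\dim\mcy_l\sim2l^{d-2}/(d-2)!$.

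Let $\chi_1,\chi_2\in C_c^\infty(\R^d)$, with $\chi_1=1$ near the scatterer and $\chi_2=1$ near $\operatorname{supp}\chi_1$. For $f\in L^2(\Sp)$ define the incident and total fields
$$u_f(x)=\int_{\Sp}e^{i\lambda x\cdot\omega}f(\omega)\,d\omega,\qquad e_f=(1-\chi_1)u_f-R(\lambda)[\Delta,\chi_1]u_f.$$
For large $|x|$ we have $e_f=u_f-R_0(\lambda)g$ with $g$ compactly supported. The scattering matrix is $S=I+A$, where
\begin{equation}\label{e:A}
A(\lambda)f(\theta)=-i\kappa\lambda^{d-2}\int e^{-i\lambda x\cdot\theta}g(x)\,dx,\qquad\kappa=\pi(2\pi)^{-d}.
\end{equation}
One can always take $g=[\Delta,\chi_2]R(\lambda)[\Delta,\chi_1]u_f$; compare \cite{PZ}. For a potential one can take $g=Ve_f$, and for an obstacle the distribution $g=(\Delta+\lambda^2)(1_\Omega e_f)$.

For $\lambda>0$ the operator $S(\lambda)$ is unitary. If $f$ is smooth and $\rho\to\infty$, then
\begin{equation}\label{e:far}
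e_f(\rho\theta)=\Big(\frac{2\pi}{\lambda\rho}\Big)^{\frac{d-1}2}\Big(e^{-i\tau}f(-\theta)+e^{i\tau}S(\lambda)f(\theta)+O(\rho^{-1})\Big),
\end{equation}
where $\tau=\lambda\rho-(d-1)\pi/4$. This is the first term of a full expansion which may be differentiated in $\rho$ and $\lambda$.

We use two known relations between determinants and resonances. In both, $\lambda\in\Lambda_0$ and $|\lambda|\ge C_0$.
\begin{itemize}
\item[(R1)] For odd $d$, $S$ is holomorphic and unitary on $\R\setminus\{0\}$. The order of vanishing of $\det S$ at $\lambda$ is the multiplicity of $-\lambda$ as a resonance \cite[Chapters 3, 4]{DZ}.
\item[(R2)] For even $d$ and $m\ge1$, the order of vanishing of $\det(I+mA)$ at $\lambda$ is the multiplicity of $e^{im\pi}\lambda$ as a resonance. Moreover $n_{-m}=n_m$ \cite[Proposition 3.5, Theorem 4.5]{CH3}.
\end{itemize}

By a \emph{sector} we mean a closed subspace $\mcv\subset L^2(\Sp)$, spanned by spherical harmonics, whose orthogonal projection commutes with every $S(\lambda)$. We put $s_\mcv=\det(S|_\mcv)$. Then $\det S=s_\mcv s_{\mcv^\perp}$, and both factors are holomorphic in $\Lambda_0\cap\{|\lambda|\ge C_0\}$. So for odd $d$, by (R1),
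\begin{equation}\label{e:zeros}
s_\mcv\text{ has at most $n(r)$ zeros in }\Lambda_0\cap\{C_0\le|\lambda|\le r\}.
\end{equation}
For a centrally symmetric scatterer, the spaces $\mcv_\pm=\{f:\mcr f=\pm f\}$ are sectors.

\subsection{Upper bounds}

\begin{lemma}\label{l:up}
There is a $C$ such that the following hold for $\lambda\in\Lambda_0$ with $|\lambda|\ge C_0$, where $M=M(\lambda)=e^{C|\lambda|}(1+1/\Im\lambda)$.

If $f$ is orthogonal to the harmonics of degree less than $l$, then
\begin{equation}\label{e:decay}
\|A(\lambda)f\|\le Me^{-l}\|f\|.
\end{equation}
For every sector $\mcv$ and $t\ge1$,
\begin{equation}\label{e:had}
\log|\det(I+tA|_\mcv)|\le\sum_l\dim(\mcv\cap\mcy_l)\log(1+tMe^{-l})\le C(\log tM)^d,
\end{equation}
and the same bounds hold with $|A|$ in place of $A$. Finally, if $d$ is odd, then $\log|s_\mcv(\lambda)|\le C'|\lambda|^d$ for $\Im\lambda\ge0$ and $|\lambda|\ge C_0+1$.
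\end{lemma}

\begin{proof}
For such $f$, the first $l$ terms of the Taylor series of $e^{i\lambda x\cdot\omega}$ do not contribute to $u_f$. Since $\sum_{j\ge l}s^j/j!\le e^{es-l}$ for $s\ge0$, we get $|u_f|+|\nabla u_f|\le e^{C|\lambda|-l}\|f\|$ on a fixed ball. The spectral theorem gives $\|R(\lambda)\|\le C/\Im\lambda$. Now \eqref{e:decay} follows from \eqref{e:A} after moving $[\Delta,\chi_2]$ onto the exponential.

Hadamard's inequality in a basis of spherical harmonics gives \eqref{e:had}. For odd $d$ we have $|s_\mcv|=1$ on the real axis. Hence $\log^+|s_\mcv|$, extended by zero to the lower half plane, is subharmonic in $|\lambda|>C_0$. By \eqref{e:had} its mean over the unit disc about $\lambda$ is $O(|\lambda|^d)$.
\end{proof}

For a potential we can say more. Let $U(\lambda)f$ be the restriction of $u_f$ to a ball containing $\operatorname{supp}V$. Then
\begin{equation}\label{e:born}
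A=-i\kappa\lambda^{d-2}U(\bar\lambda)^*\,T\,U(\lambda),\qquad T=V(I+R_0(\lambda)V)^{-1}.
\end{equation}
The cut-off free resolvent has norm $O(1/|\lambda|)$ for large $\lambda$ within distance $1$ of $\Lambda_0$, so $T=V+O(1/|\lambda|)$ there. Thus \eqref{e:decay} and \eqref{e:had} hold with $M=e^{C|\lambda|}$ up to the boundary of $\Lambda_0$.

Moreover $\|U(\lambda)\|_2\le C$ for $|\Im\lambda|\le1$, and $\|U(\lambda)\|\le C\lambda^{-(d-1)/2}$ for $\lambda\ge1$ by the standard trace estimate for the sphere. With Cauchy's estimate this gives
\begin{equation}\label{e:real}
\|A(\lambda)\|\le C/\lambda,\qquad\|A(\lambda)\|_1+\|A'(\lambda)\|_1\le C\lambda^{d-2}\qquad(\lambda\ge C_0).
\end{equation}

\subsection{The real axis}

Let $F(\lambda)$ be smooth and nonzero for large positive $\lambda$. We say that $F$ has \emph{Weyl coefficient} $a\in\R$ if
$$r^{-d}\,\partial_x\arg F(rx)\longrightarrow-a\,\partial_x(x^d)\quad\text{in }\mathcal D'(0,\infty),\text{ as }r\to\infty.$$
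This holds in particular if $\arg F(\lambda)=-a\lambda^d+o(\lambda^d)$. For a potential, \eqref{e:real} shows that for fixed $m$ and any sector
\begin{equation}\label{e:potphase}
\tr\log(I+mA(\lambda)|_\mcv)=O(\lambda^{d-2})\qquad(\lambda\to+\infty).
\end{equation}
So the corresponding determinants have Weyl coefficient $0$.

For obstacles we need a weak form of the Weyl law for the scattering phase \cite{M2}, in each parity sector. We prove it by a commutator argument of the kind used in \cite{Ro}. Put
$$a_d=\pi(2\pi)^{-d}|\Sp|/d.$$

\begin{lemma}\label{l:weyl}
For an obstacle with either boundary condition, $\det S$ has Weyl coefficient $2a_d|\mco|$. If $\mco=-\mco$, each of $s_{\mcv_\pm}$ has Weyl coefficient $a_d|\mco|$.
\end{lemma}

\begin{proof}
Let $X(x)=\chi_1(x)x$ and $Q=[-\Delta,X\cdot\nabla]$. The differential operator $Q$ has compactly supported coefficients and principal symbol $2\sum\partial_jX_k\,\xi_j\xi_k$. It equals $-2\Delta$ near $\overline\mco$.

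For $\lambda>0$ and a spherical harmonic $f$, set $v=\lambda\partial_\lambda e_f-(x-X)\cdot\nabla e_f$. Then $v$ satisfies the boundary condition, and $(-\Delta-\lambda^2)v=Qe_f$. The operator $\lambda\partial_\lambda-x\cdot\nabla$ annihilates functions of $\lambda x$. Hence $v$ has the asymptotics \eqref{e:far}, with no incoming term and with $\lambda S'f$ in place of $Sf$. Green's formula on large balls gives
$$\int_\Omega Qe_f\,\overline{e_f}\,dx=-2i\lambda^2(2\pi/\lambda)^{d-1}\langle S'f,Sf\rangle.$$

Let $\phi\in C_c^\infty(0,\infty)$. The kernel of $\phi(\sqrt P/r)$ is
$$K_r(x,y)=(2\pi)^{-d}\int\phi(\lambda/r)\sum_fe_f(x)\overline{e_f(y)}\,\lambda^{d-1}d\lambda,$$
where $f$ runs over an orthonormal basis of spherical harmonics. Therefore
\begin{equation}\label{e:trace}
\frac1\pi\int\phi(\lambda/r)\,\lambda^2\,\partial_\lambda\arg\det S(\lambda)\,d\lambda=\int_\Omega Q_xK_r(x,y)|_{y=x}\,dx.
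\end{equation}
If $\mco=-\mco$, then $e_f$ has the parity of $f$. So \eqref{e:trace} also holds for $s_{\mcv_\pm}$, with $K_r$ replaced by $\frac12(K_r(x,y)\pm K_r(x,-y))$.

We have $\|e^{-tP}\|_{L^2\to L^\infty}\le Ct^{-d/4}$ for $t\le1$ \cite[Chapter 2]{Da}. Hence $|K_r|\le Cr^d$ and $|\Delta_xK_r|\le Cr^{d+2}$ on $\Omega\times\Omega$. On compact subsets of $\Omega\times\Omega$, finite speed of propagation shows that $K_r$ agrees with the free kernel up to $O(r^{-\infty})$, with all derivatives.

It follows that $r^{-d-2}(Q_xK_r)(x,\pm x)$ is uniformly bounded on $\Omega$. With the minus sign it tends to $0$ for $x\ne0$. With the plus sign it tends to
$$\frac2d\,\operatorname{div}X(x)\,(2\pi)^{-d}|\Sp|\int\phi(t)t^{d+1}dt.$$
Since $\int_\Omega\operatorname{div}X=-d|\mco|$, dominated convergence in \eqref{e:trace} proves the lemma.
\end{proof}

\subsection{The imaginary axis}

For $\lambda=i\sigma$ the kernel $e^{-\sigma x\cdot\omega}$ defining $u_f$ is real. Thus \eqref{e:A} becomes
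\begin{equation}\label{e:B}
A(i\sigma)=-i^{d-1}\kappa\sigma^{d-2}\,\mcr B(\sigma),\qquad\langle B(\sigma)f,f\rangle=\int g\,\overline{u_f}\,dx.
\end{equation}

\begin{lemma}\label{l:sign}
Let $\sigma$ be large. For every potential and every obstacle, $B(\sigma)$ is self-adjoint. For an obstacle,
$$\pm\langle Bf,f\rangle\ge\sigma^2\int_\mco|u_f|^2,$$
with $+$ for the Dirichlet and $-$ for the Neumann condition. For a potential satisfying \eqref{e:sign}, with $\pm V\ge0$ on $\{\chi\neq1\}$,
$$\pm\langle Bf,f\rangle\ge\tfrac12\int|V||u_f|^2.$$
\end{lemma}

\begin{proof}
We drop the subscript $f$. For an obstacle write $e=u+w$ with $w\in H^1(\Omega)$. Let $\nu$ be the normal pointing out of $\mco$, and put $q_D(v)=\int_D(|\nabla v|^2+\sigma^2|v|^2)$. Green's formula gives
$$\langle Bf,f\rangle=\int_{\partial\mco}(\bar u\,\partial_\nu e-e\,\partial_\nu\bar u),$$
together with $\int_{\partial\mco}\bar u\,\partial_\nu u=q_\mco(u)$ and $\int_{\partial\mco}\bar w\,\partial_\nu w=-q_\Omega(w)$. Inserting the boundary condition, we find $\langle Bf,f\rangle=\pm(q_\mco(u)+q_\Omega(w))$.

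For a potential we have $u=e+R_0(i\sigma)Ve$. Hence
$$\langle Bf,f\rangle=\int V|e|^2+\langle Ve,R_0(i\sigma)Ve\rangle,$$
which is real. Put $J=\int|V||e|^2$. Since $\|R_0(i\sigma)\|=\sigma^{-2}$, the last term is $O(\sigma^{-2})J$, and $\int|V||u|^2=(1+O(\sigma^{-2}))J$.

Now assume \eqref{e:sign}. Multiplying $(-\Delta+\sigma^2+V)e=0$ by $\chi^2\bar e$ and integrating gives
$$\int|\nabla(\chi e)|^2+\int(\sigma^2+V)\chi^2|e|^2=\int|\nabla\chi|^2|e|^2\le CJ.$$
So $\int_{\{\chi=1\}}|e|^2\le C\sigma^{-2}J$, and $\pm\int V|e|^2=(1+O(\sigma^{-2}))J$.
\end{proof}

\section{Holomorphic functions with few zeros}\label{s:few}

The next lemma says that if a function has few zeros, its size in the upper half plane is determined by its behavior on a real interval. For $0<\alpha<\beta$ put
$$D(\alpha,\beta)=\{z:\alpha<|z|<\beta,\ \Im z>0\}.$$

\begin{lemma}\label{l:few}
Let $D=D(\alpha,\beta)$ and $r_k\to\infty$. Let $F_k$ be holomorphic near $\overline D$ and nonzero on $[\alpha,\beta]$, and put $u_k=r_k^{-d}\log|F_k|$. Assume that
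\begin{itemize}
\item[(i)] $u_k\le C$ on $\overline D$;
\item[(ii)] $F_k$ has $o(r_k^d)$ zeros in $D$;
\item[(iii)] $u_k\to0$ uniformly on $(\alpha,\beta)$, and $r_k^{-d}\partial_x\arg F_k\to-a\,\partial_x(x^d)$ in $\mathcal D'(\alpha,\beta)$.
\end{itemize}
Then $u_k\to a\Im z^d$ in $L^1_{\rm loc}(D)$. Moreover $u_k\le a\Im z^d+o(1)$ uniformly on compact subsets of $D$.
\end{lemma}

\begin{proof}
Using a conformal map of $D$ onto the disc, form the finite Blaschke product $b_k$ with the zeros of $F_k$ in $D$. It has modulus $1$ on $\partial D$ and extends analytically across $(\alpha,\beta)$. By (ii), its argument has total variation $o(r_k^d)$ on that interval. The Green functions of $D$ are uniformly bounded in $L^1(D)$, so $r_k^{-d}\log|b_k|\to0$ in $L^1(D)$.

The function $h_k=r_k^{-d}\log|F_k/b_k|$ is harmonic in $D$, and $u_k\le h_k\le C$ by the maximum principle. It suffices to show that $h_k\to a\Im z^d$ locally uniformly. Write $z=x+iy$. On $(\alpha,\beta)$ we have $h_k\to0$ uniformly and, by the Cauchy--Riemann equations, $\partial_yh_k\to a\,\partial_x(x^d)$ in distributions.

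Choose a closed interval $J\subset(\alpha,\beta)$ and $\eta\in C_c^\infty(\alpha,\beta)$ with $\eta=1$ on $J$. Let $p_k$ be the Poisson integral of $\eta h_k$ in the upper half plane. Then $p_k\to0$ uniformly, and $\partial_yp_k(\cdot,0)=-|D_x|(\eta h_k)\to0$ in distributions. Replacing $h_k$ by $h_k-p_k$, we may assume $h_k=0$ on $J$.

Let $H$ be the upper half disc with diameter $J$, and parametrize its semicircle by the angle, $\zeta=\zeta(\theta)$. Then
$$h_k(z)=\int_0^\pi p(z,\theta)\,h_k(\zeta(\theta))\,d\theta,$$
where $p$ is the Poisson kernel of $H$. In the concentric half disc $H'$ of half the radius, $p(z,\theta)$ is bounded above and below by positive multiples of $y\sin\theta$.

Take a nonzero test function $\phi\ge0$ supported in the diameter of $H'$. The numbers $\int\phi\,\partial_yh_k(x,0)\,dx$ are bounded, and $h_k$ is bounded above. Hence $\int_0^\pi|h_k(\zeta(\theta))|\sin\theta\,d\theta$ is bounded, and so $h_k$ is uniformly bounded on $H'$. By Harnack's inequality it is locally uniformly bounded in $D$.

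By odd reflection across the diameter of $H'$, each subsequence has a further subsequence converging locally uniformly in $D$, and in $C^\infty$ near the midpoint of $J$. The limit is harmonic and has the Cauchy data of $a\Im z^d$ on an interval. It therefore equals $a\Im z^d$.
\end{proof}

\section{Scatterers with a rotational symmetry}\label{s:rot}

In this section $d\ge3$ is odd. Together with Lemma \ref{l:weyl}, the following theorem proves the rotational case of Theorem \ref{t:obst}. By the Weyl law of \cite{Ro}, it also applies to any smooth compactly supported perturbation of the Euclidean metric which is invariant under such a group and changes the volume.

\begin{thm}\label{t:rot}
Let $P$ be a black box operator whose scattering matrix commutes with a nontrivial one-parameter group of rotations. Suppose that $\det S$ has Weyl coefficient $a\ne0$. Then $n(r)\ge cr^d$ for some $c>0$ and all large $r$.
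\end{thm}

\begin{proof}
Write $d=2p+1$. Choose coordinates $(\zeta_1,\dots,\zeta_p,x_d)\in\C^p\times\R$, and normalize the parameter, so that the group acts by $\zeta_j\mapsto e^{it\gamma_j}\zeta_j$ with $\gamma_1=1$ and $|\gamma_j|\le1$. Let $L$ be its self-adjoint generator on $L^2(\Sp)$.

The space $\mcy_0\oplus\dots\oplus\mcy_N$ is spanned by the monomials $\zeta^\mu\bar\zeta^\nu x_d^j$ with $j\in\{0,1\}$ and degree at most $N$. These are eigenfunctions of $L$ with eigenvalues $\gamma\cdot(\mu-\nu)$. Thus $|L|\le N$ on this space. Fixing all exponents except $\mu_1$, we also see that
\begin{equation}\label{e:count}
\text{at most $2(2s+1)(N+1)^{d-2}$ of these eigenvalues lie in $[-s,s]$.}
\end{equation}

Suppose the theorem is false, so that $n(r_k)=o(r_k^d)$ for a sequence $r_k\to\infty$. Let $D=D(\frac12,1)$. By Lemmas \ref{l:up} and \ref{l:few},
$$u_k(z):=r_k^{-d}\log|\det S(r_kz)|\longrightarrow a\Im z^d\quad\text{in }L^1_{\rm loc}(D).$$
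Fix $\epsilon>0$, and let $\mcv_k$ be the spectral subspace on which $|L|\le\epsilon r_k$. It is a sector, so $u_k=v_k+w_k$ with
$$v_k(z)=r_k^{-d}\log|s_{\mcv_k}(r_kz)|,\qquad w_k(z)=r_k^{-d}\log|s_{\mcv_k^\perp}(r_kz)|.$$

We claim that $w_k\to0$ in $L^1_{\rm loc}$ of the half disc $\{|z|<1,\ \Im z>0\}$. On each relatively compact open subset, $w_k$ is subharmonic for large $k$ and uniformly bounded above. By \eqref{e:zeros}, the mass of $\Delta w_k$ there tends to $0$. The space $\mcv_k^\perp$ contains only harmonics of degree greater than $\epsilon r_k$, so by \eqref{e:decay}
$$\big\|A(r_kz)|_{\mcv_k^\perp}\big\|_1\le M(r_kz)\sum_{l>\epsilon r_k}e^{-l}\dim\mcy_l .$$
This tends to $0$ if $\Im z>0$ and $|z|$ is less than a small multiple of $\epsilon$. Hence $w_k\to0$ locally uniformly on a nonempty open set.

By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{H}, every subsequence of $(w_k)$ has a subsequence converging in $L^1_{\rm loc}$. The limit is harmonic and vanishes on an open set, so it is zero. This proves the claim, and shows that $v_k\to a\Im z^d$ in $L^1_{\rm loc}(D)$.

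On the other hand, there is a $C_1$ such that on each compact subset of $D$ we have $M(r_kz)\le e^{C_1r_k}$ for large $k$. In \eqref{e:had} with $t=1$, the terms with $l>2C_1r_k$ then sum to $o(1)$. By \eqref{e:count}, the other terms sum to at most
$$2(2\epsilon r_k+1)(2C_1r_k+1)^{d-2}(C_1r_k+1).$$
Thus $a\Im z^d\le C\epsilon$ on $D$, with $C$ independent of $\epsilon$. Letting $\epsilon\to0$ gives $a\Im z^d\le0$ on $D$. Since $\Im z^d$ takes both signs there, $a=0$. This is a contradiction.
\end{proof}

\section{Centrally symmetric scatterers in odd dimensions}\label{s:odd}

Again $d\ge3$ is odd. Let $\mcv$ be $\mcv_+$ or $\mcv_-$. For a bounded measurable set $E\subset\R^d$ and $\lambda=i\sigma$, define a nonnegative trace class operator $G_E$ on $\mcv$ by
$$\langle G_Ef,f\rangle=\int_E|u_f|^2dx.$$
The point of the next proposition is that its constant exceeds the Weyl constant $a_d$, whatever the shape of $E$. The proof uses a continuous form of the submodularity of $\log\det$.

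\begin{prop}\label{p:vol}
For every bounded measurable $E$,
$$\liminf_{\sigma\to\infty}\sigma^{-d}\log\det(I+G_E)\ge(5/4)^d\,a_d\,|E|.$$
\end{prop}

\begin{proof}
Define $k_x\in\mcv$ by $u_f(x)=\langle f,k_x\rangle$, so that $G_E=\int_E\langle\cdot,k_x\rangle k_x\,dx$. Let $\mathbb B(\rho)$ be the ball of radius $\rho$ about $0$. We differentiate $\log\det(I+G_{E\cap\mathbb B(\rho)})$ in $\rho$, and use $G_{E\cap\mathbb B(\rho)}\le G_{\mathbb B(\rho)}$. This gives
\begin{equation}\label{e:chain}
\log\det(I+G_E)=\int_E\big\langle(I+G_{E\cap\mathbb B(|x|)})^{-1}k_x,k_x\big\rangle dx\ge\int_EH_\sigma(x)\,dx,
\end{equation}
where $H_\sigma(x)=\langle(I+G_{\mathbb B(|x|)})^{-1}k_x,k_x\rangle$.

For $Y\in\mcy_l$ we have $u_Y(\rho\theta)=(-1)^l\iota_l(\sigma\rho)Y(\theta)$, with
$$\iota_l(t)=(2\pi)^{d/2}t^{1-d/2}I_{l+d/2-1}(t)=2\pi^{d/2}\sum_{j\ge0}\frac{(t/2)^{l+2j}}{j!\,\Gamma(l+j+d/2)}.$$
The function $t^{-l}\iota_l(t)$ is increasing. Hence $G_{\mathbb B(\rho)}$ acts on $\mcy_l$ as the scalar
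$$\int_0^\rho\iota_l(\sigma t)^2t^{d-1}dt\le\frac{\rho^d\,\iota_l(\sigma\rho)^2}{2l+d}.$$
By the addition theorem, for $|x|=\rho>0$,
$$H_\sigma(x)\ge\frac1{|\Sp|}\sum_{l:\ \mcy_l\subset\mcv}\dim\mcy_l\,\Big(\iota_l(\sigma\rho)^{-2}+\frac{\rho^d}{2l+d}\Big)^{-1}.$$

If $1\le l\le\frac54\sigma\rho$, the first term of the series for $\iota_l$ and Stirling's formula give $\iota_l(\sigma\rho)\ge c\,l^{-d}(2e/5)^l$. Since $2e/5>1$, in this range the $l$th summand is $(1+o(1))\,4l^{d-1}\rho^{-d}/(d-2)!$ as $l\to\infty$, uniformly in $\sigma$. Summing over the $l$ of one parity, we obtain
$$\liminf_{\sigma\to\infty}\sigma^{-d}H_\sigma(x)\ge(5/4)^d\,b_d,\qquad b_d=\frac2{d\,(d-2)!\,|\Sp|}.$$
For odd $d$ we have $|\Sp|=2(2\pi)^{(d-1)/2}/(d-2)!!$, and therefore
$$b_d/a_d=(d-2)!!/(d-3)!!\ge1.$$
Fatou's lemma in \eqref{e:chain} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obst} for $\mco=-\mco$, and of Theorem \ref{t:pot}(a)]
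For an obstacle let $E=\mco$. For a potential let $E=\{|V|>\delta\}$, with $\delta>0$ chosen so that $|E|>0$.

By symmetry $B(\sigma)$ commutes with $\mcr$, and $i^{d-1}=\pm1$. By \eqref{e:B} and Lemma \ref{l:sign}, on one of the two sectors $\mcv_\pm$ we have $A(i\sigma)\ge G_E$ for all large $\sigma$. Call this sector $\mcv$. Proposition \ref{p:vol} gives
\begin{equation}\label{e:big}
\liminf_{\sigma\to\infty}\sigma^{-d}\log s_\mcv(i\sigma)>a_d|E|.
\end{equation}

Suppose that $n(r_k)=o(r_k^d)$ for a sequence $r_k\to\infty$. We apply Lemma \ref{l:few} to $F_k(z)=s_\mcv(r_kz)$ on $D(\frac12,1)$. Hypothesis (i) holds by Lemma \ref{l:up}, and (ii) by \eqref{e:zeros}. Hypothesis (iii) holds with $a=a_d|E|$ for an obstacle, by Lemma \ref{l:weyl}, and with $a=0$ for a potential, by \eqref{e:potphase}.

Evaluating the conclusion at $z=3i/4$ and putting $\sigma_k=3r_k/4$, we get
$$\limsup_{k\to\infty}\sigma_k^{-d}\log s_\mcv(i\sigma_k)\le|a|\le a_d|E|.$$
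This contradicts \eqref{e:big}.
\end{proof}

The proof counts only zeros of $s_\mcv$, and $s_\mcv(i\sigma)\ge1$ for large $\sigma$. So in the centrally symmetric case the lower bound remains true if the purely imaginary resonances are discarded.

\section{Even potentials in even dimensions}\label{s:even}

In this section $d\ge2$ is even and $P=-\Delta+V$. Since $V$ may change sign, we have no lower bound for $B(\sigma)$. Instead we show that $A(\lambda)$ must have many exponentially large singular values somewhere in the first quadrant, and then transfer this to the imaginary axis. The first two results do not use symmetry.

\begin{lemma}\label{l:many}
There is a $c_0>0$ such that for all large $\lambda>0$ the operator $A(\lambda)$ has at least $c_0\lambda^{d-1}$ eigenvalues of modulus at least $c_0/\lambda$.
\end{lemma}

\begin{proof}
Let $A_1$ be given by \eqref{e:born} with $T$ replaced by $V$. Its kernel is $-i\kappa\lambda^{d-2}\widehat V(\lambda(\theta-\omega))$. Rescaling near $\theta=\omega$ and using Fatou's lemma, we get
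$$\liminf_{\lambda\to\infty}\lambda^{3-d}\|A_1\|_2^2\ge\kappa^2\int_{\Sp}\int_{\omega^\perp}|\widehat V(\xi)|^2d\xi\,d\omega>0.$$
Also $\|A-A_1\|_2\le C\lambda^{d-3}\|U\|\,\|U\|_2\le C\lambda^{(d-5)/2}$. Since $A(\lambda)$ is normal, its eigenvalues satisfy $\sum|\mu_j|^2\ge c\lambda^{d-3}$.

By \eqref{e:real}, those with $|\mu_j|<\delta/\lambda$ contribute at most $C\delta\lambda^{d-3}$ to this sum, and each of the others contributes at most $C\lambda^{-2}$. Taking $\delta$ small proves the lemma.
\end{proof}

Put $\Sigma(s)=\{\lambda:C_0\le|\lambda|\le s,\ 0\le\arg\lambda\le\pi/2\}$.

\begin{prop}\label{p:large}
For every potential,
$$\liminf_{r\to\infty}\ r^{-d}\max_{\lambda\in\Sigma(2r)}\log\det(I+|A(\lambda)|)>0.$$
\end{prop}

\begin{proof}
Suppose the maximum is $o(r^d)$ along a sequence $r\to\infty$, to which we restrict. Let $N=\lfloor c_0r^{d-1}\rfloor$, and let $Z(\lambda)$ be the coefficient of $t^N$ in
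$$\det(I+A-tA^2)=\prod_j(1+\mu_j-t\mu_j^2),$$
where the $\mu_j$ are the eigenvalues of $A=A(\lambda)$. The function $Z$ is holomorphic near $\Sigma(2r)$. By Cauchy's estimate on $|t|=s^2$ and Weyl's inequality,
$$|Z|\le s^{-2N}\det(I+|A|)\det(I+s|A|)^2\qquad(s\ge1).$$

Taking $s=1$ gives $\log|Z|\le o(r^d)$ on $\Sigma(2r)$. Taking $s=e^{\delta r}$, and using \eqref{e:had} with $M=e^{C|\lambda|}$, gives $\log|Z|\le-2\delta rN+C(\delta r)^d$ on $\Sigma(\delta r)$. We fix $\delta\in(0,1)$ so small that for large $r$
\begin{equation}\label{e:small}
\log|Z|\le-c_0\delta r^d\quad\text{on }\Sigma(\delta r).
\end{equation}

For real $\lambda$ we have $|1+\mu_j|=1$, that is, $-\mu_j^2=(1+\mu_j)|\mu_j|^2$. Hence
$$\det(I+A-tA^2)=\det S\cdot\prod_j(1+t|\mu_j|^2).$$
So $Z/\det S\ge0$ on $[C_0,2r]$. By Lemma \ref{l:many} we also have $|Z(r)|\ge(c_0/r)^{2N}$, so $\log|Z(r)|\ge-o(r^d)$.

We now remove the phase. By \eqref{e:real}, $\det S=e^{i\vartheta}$ on $[C_0,2r]$ with $|\vartheta|+|\vartheta'|\le Cr^{d-2}$. Extend $\vartheta$ to a real Lipschitz function supported in $[C_0-1,2r+1]$ which satisfies bounds of the same form, and put
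$$\Theta(\lambda)=\frac1\pi\int\frac{\vartheta(t)}{t-\lambda}\,dt.$$
This function is holomorphic in the upper half plane, continuous on its closure, and $O(r^{d-2}\log r)$ there. On the real axis $\Im\Theta=\vartheta$. Thus $Ze^{-\Theta}$ is real on $[C_0,2r]$, and it extends across this interval by reflection.

The function $v(z)=r^{-d}\log|(Ze^{-\Theta})(rz)|$ is therefore subharmonic near the disc $\{|z-1|\le1-\delta/2\}$ for large $r$. It satisfies $v\le o(1)$ on this disc, and $v(1)\ge-o(1)$. By \eqref{e:small}, $v\le-c_0\delta+o(1)$ on the part of the disc where $|z|<\delta$, which has fixed positive area. This contradicts the mean value inequality at $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pot}(b)]
By (R2) we may assume $m\ge1$. Put $F=\det(I+mA)$, and suppose that $\liminf n_m(r)/r^d=0$. Dividing a suitable sequence of radii by a sequence tending slowly to infinity, we find $r_k\to\infty$ such that $n_m(\beta r_k)=o(r_k^d)$ for every fixed $\beta$.

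By (R2), \eqref{e:had} and \eqref{e:potphase}, Lemma \ref{l:few} applies to $F(r_kz)$ on every $D(\alpha,\beta)$, with $a=0$. Since also $\log|F(i\sigma)|\le C\sigma^d$, it follows that for every fixed $\beta$
\begin{equation}\label{e:axis}
\max_{C_0\le\sigma\le\beta r_k}\log|F(i\sigma)|\le o(r_k^d).
\end{equation}

Let $s_1\ge s_2\ge\cdots$ be the singular values of $A(\lambda)$, and put
$$W_N(\lambda)=\log\big\|\textstyle\bigwedge^NA(\lambda)\big\|=\displaystyle\sum_{j\le N}\log s_j,\qquad W_0=0.$$
Each $W_N$ is subharmonic. Since $V$ is even and $d$ is even, $A(i\sigma)$ is skew-adjoint, by \eqref{e:B} and Lemma \ref{l:sign}; see also \cite[Corollary 2.4]{CH3}. Therefore
$$W_N(i\sigma)\le\tfrac12\sum_j\log(1+m^2s_j^2)=\log|F(i\sigma)|\quad\text{for all }N.$$

By \eqref{e:decay} there is a $C_2$ such that $\sum_{j>C_2r_k^{d-1}}s_j\le1$ on $\Sigma(2r_k)$ for large $k$. On that set we then have
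\begin{equation}\label{e:maxN}
\log\det(I+|A|)\le\max_{0\le N\le C_2r_k^{d-1}}W_N+O(r_k^{d-1}).
\end{equation}

Fix $\beta\ge4$, and let $N\le C_2r_k^{d-1}$. We estimate $W_N$ on the boundary of $\Sigma(\beta r_k)$, uniformly in $N$.
\begin{itemize}
\item On the inner arc and the real segment, $\|A\|\le C$, so $W_N\le O(r_k^{d-1})$.
\item On the imaginary segment, $W_N\le o(r_k^d)$ by \eqref{e:axis}.
\item On the outer arc, $\|A\|\le e^{C\beta r_k}$, so $W_N\le C\beta r_k^d$.
\end{itemize}
The region lies in a quadrant, so the harmonic measure of the outer arc at points of $\Sigma(2r_k)$ is at most $C\beta^{-2}$. The maximum principle gives
$$W_N\le(C/\beta+o(1))\,r_k^d\quad\text{on }\Sigma(2r_k),$$
with $C$ independent of $\beta$ and $N$. Since $\beta$ is arbitrary, \eqref{e:maxN} shows that $\log\det(I+|A|)=o(r_k^d)$ uniformly on $\Sigma(2r_k)$. This contradicts Proposition \ref{p:large}.
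\end{proof}

\end{document}
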